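\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\begin{document}

\title{On the monodromy of $\mathfrak{sl}_N$ conformal blocks\\ with one moving point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a smooth projective complex curve $C$ of genus $g\geq 0$ with distinct points $p_1,\dots,p_n$, and put $C^\circ=C\setminus\{p_1,\dots,p_n\}$. Fix integers $N\geq 2$, $k\geq 1$ and Young diagrams
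$$\lambda_i=(k\geq\lambda_{i,1}\geq\dots\geq\lambda_{i,N}\geq 0).$$
Label $p_i$ by the representation $V_{\lambda_i}$ of $\mathfrak{sl}_N$, and a further point $x\in C^\circ$ by the standard representation $V=V_{\varpi_1}$. As $x$ varies, the conformal blocks of level $k$ form a vector bundle on $C^\circ$. We assume that it is non-zero. Then $N$ divides $1+\sum|\lambda_i|$, and in particular $n\geq 1$.

The connection of \cite{TUY} on this bundle defines a projective representation $\rho$ of $\pi_1(C^\circ)$. It is the restriction of the $\mathrm{SU}(N)$ quantum representation of the mapping class group to the point-pushing subgroup of $x$. Since $\pi_1(C^\circ)$ is free, we may lift $\rho$ to a linear representation.

In \cite{KS}, Koberda and Santharoubane prove that $\rho$ is irreducible when $N=2$. They use the Kauffman relation to write the operator attached to a simple loop as a combination of two point-pushing operators, and this relation is special to $N=2$. The irreducibility theorems of \cite{Ro}, \cite{KM} and \cite{DGS} also concern $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$. For larger $N$, Andersen and Fjelstad \cite{AF} prove reducibility results for closed surfaces, and Belkale \cite{B4} obtains irreducible rigid local systems from special labels in genus $0$. As far as we know, the decomposition of $\rho$ for $N\geq 3$ has remained open. We determine it in every genus.

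\begin{prop}\label{P}
Let $N$, $k$ and the $\lambda_i$ be as above.
\begin{enumerate}
\item If $g\geq 1$, then $\rho$ is irreducible.
\item If $g=0$, then $\rho$ is the direct sum of $m$ copies of a single irreducible representation. One has $m=1$ if $(\lambda_1/k,\dots,\lambda_n/k,\varpi_1/k)$ satisfies all the multiplicative Horn inequalities strictly. In general, either $m=1$, or $m$ is the dimension of the space of conformal blocks of smaller rank described in Proposition \ref{wall}.
\end{enumerate}
\end{prop}

Multiplicities do occur, so the theorem of \cite{KS} does not extend unchanged. Take $g=0$, $N=3$, $\lambda_1=\lambda_2=\lambda_3=(1,1,0)$, $\lambda_4=(3,2,0)$ and $k$ large. The conformal blocks form the multiplicity space of $V_{(4,2,1)}$ in $(\Lambda^2V)^{\otimes 3}\otimes V$, which has dimension $2$ by Pieri's rule. As $V_{(4,2,1)}$ does not occur in $(\Lambda^2V)^{\otimes 2}\otimes\Lambda^3V$, the monodromies around $p_1,p_2,p_3$ are scalar. Hence $\rho$ is scalar.

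In Section 2 we extend the conformal blocks to a parabolic bundle $\cV$ on $C$ whose endomorphisms form the commutant of $\rho$. It is the Fourier--Mukai transform of a theta bundle on a moduli stack, so it is a non-abelian version of the bundles of Raynaud \cite{Ra} (compare \cite{PP}). In Section 3 we show that in positive genus a very general parabolic bundle of a suitable type has exactly one non-zero map to $\cV$, up to scalars. By rank-level duality these maps generate $\cV$ over $C^\circ$, and it follows that $\cV$ is simple. The method requires the label $V$, or its dual, at the moving point.

\section{Properties of the bundle $\cV$}

Put $\kappa=N+k$, and let $\cC\to C$ be the root stack of order $\kappa$ at each $p_i$. Vector bundles on $\cC$ are parabolic bundles on $C$ with weights in $\{0,1/\kappa,\dots,(\kappa-1)/\kappa\}$, see \cite{Bo}. Degrees and determinants refer to the underlying bundles. The \emph{class} of a sheaf is its numerical class; for a bundle it records the rank, the degree and the weights.

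We use the following standard facts about coherent sheaves on $\cC$. One has $\Ext^2=0$, so $\Ext^1(E,F)$ surjects onto $\Ext^1(E',F'')$ whenever $E'$ is a subsheaf of $E$ and $F''$ is a quotient of $F$. The stack of sheaves is smooth, of dimension $-\chi(F,F)$ at $F$. Extensions of $F''$ by $F'$ form a vector bundle stack of rank $-\chi(F'',F')$ over the stack of pairs $(F',F'')$.

Let $\gamma$ be the class of the bundles $G$ of rank $N$ and degree $0$, with complete flags $0=G_{i,0}\subset\dots\subset G_{i,N}=G_{p_i}$, such that
$$G_{i,N-j+1}/G_{i,N-j}\quad\text{has weight}\quad (k-\lambda_{i,j}+j-1)/\kappa .$$
Let $\sigma$ be the class of the bundles $S$ of rank $k$ and degree $k(1-g)-(1+\sum|\lambda_i|)/N$, with complete flags $S_{i,\bullet}$ carrying the $k$ remaining weights. A morphism $a:S\to G$ on $\cC$ is then a morphism of the underlying bundles such that
\begin{equation}\label{stair}
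a(S_{i,\lambda_{i,j}})\subset G_{i,N-j}\qquad\text{for all } i,j.
\end{equation}
This amounts to $|\lambda_i|$ conditions at $p_i$, so $\chi(\sigma,\gamma)=1$.

Let $\cA$ and $\tB$ be the stacks of bundles of classes $\sigma$ and $\gamma$. Let $\cB$ be the stack of bundles of class $\gamma$ with trivialized determinant. The three stacks are smooth and irreducible. Moreover $\cB$ is unirational and $H^0(\cB,\OO)=\CC$. Let $\cG$ be the universal bundle on $\cC\times\cB$ and $\mathcal D$ the determinant bundle on $\cB$. By (\ref{stair}),
$$\cL:=\det\RHom(S,\cG)^{-1}\cong\mathcal D^k\otimes\bigotimes_{i,j}(\cG_{i,N-j+1}/\cG_{i,N-j})^{\lambda_{i,j}},$$
which does not depend on $S\in\cA$. We set
$$\cV:=\mathrm{pr}_{\cC*}(\cG\otimes\cL).$$

Choose $q\in C^\circ$ and put $U=C\setminus\{q\}$. Let $\mathcal H$ be the integrable vacuum module of level $k$, placed at $q$, and let $\mathbf V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}\otimes V$. The uniformization of $\cB$ (see \cite{Pa}, \cite{LS}) identifies the sheaf underlying $\cV$ over $U$ with
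\begin{equation}\label{unif}
\Hom_{\mathfrak{sl}_N(\OO(U))}(\mathcal H,\mathbf V\otimes\OO_U).
\end{equation}
Here $\mathfrak{sl}_N(\OO(U))$ acts on $V_{\lambda_i}$ by evaluation at $p_i$, and on $V$ by evaluation at the variable point $x\in U$, which may be one of the $p_i$. This sheaf is dual to a coherent sheaf of coinvariants. Hence $\cV$ is a vector bundle, and over $C^\circ$ it is the bundle of conformal blocks.

More generally, call two classes of bundles \emph{disjoint} if at each $p_i$ their weights, taken together, are pairwise distinct. After twisting both by a line bundle on $\cC$, we may assume that the second has degree $0$. Morphisms are then again given by (\ref{stair}) for suitable diagrams. So the constructions above apply to every disjoint pair $(\sigma,\gamma)$.

Locally on $\cB$, the complex $\RHom(S,\cG)$ is a map of vector bundles $A^0\to A^1$. If $\chi(\sigma,\gamma)=0$, its determinant is a section $\theta_S$ of $\cL$. If $\chi(\sigma,\gamma)=1$, its maximal minors define a morphism
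$$a_S:S\longrightarrow\cG\otimes\cL\quad\text{on }\cC\times\cB,$$
or equivalently a morphism $a_S:S\to\cV$. At a point $G$ of $\cB$, it vanishes if $\Ext^1(S,G)\neq 0$, and it spans $\Hom(S,G)$ otherwise. These constructions make sense for any flat family of sheaves in place of $\cG$.

\begin{prop}[R. Oudompheng]\label{SD}
Let $(\sigma,\gamma)$ be a disjoint pair with $\chi(\sigma,\gamma)=0$. The sections $\theta_S$, for $S\in\cA$, span $H^0(\cB,\cL)$.
\end{prop}

This is the surjectivity of the parabolic rank-level duality map, proved in \cite{O} after \cite{NT}, \cite{B2} and \cite{MO}. It is stated there for the partial flags determined by the diagrams. Completing the flags does not change the space of sections.

\begin{coro}\label{span}
Let $(\sigma,\gamma)$ be a disjoint pair with $\chi(\sigma,\gamma)=1$, and let $x\in C^\circ$. The sections $a_S(s)$, for $S\in\cA$ and $s\in S_x$, span $\cV_x=H^0(\cB,\cG_x\otimes\cL)$. In particular, $\cV\neq 0$ if and only if $\Ext^1(S,G)=0$ for general $(S,G)$.
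\end{coro}

\begin{proof}
Add the marked point $x$, with the diagram that has one box. The new data are a line $\CC s\subset S_x$ and a hyperplane $W\subset G_x$, and the new condition is $a(s)\in W$. The new space of sections is $H^0(\cB,\cG_x\otimes\cL)$. Expanding the new determinant along the added row gives $a_S(s)$ modulo $W$. Now apply Proposition \ref{SD}.
\end{proof}

We return to the pair attached to the data of the introduction. The representation $\rho$ is projectively unitary: see \cite{AU} and \cite{W}, and also \cite{B3} for genus $0$. In particular it is semisimple.

\begin{prop}\label{comm}
The commutant of $\rho$ is isomorphic to the algebra $\End(\cV)$ of endomorphisms of $\cV$ on $\cC$.
\end{prop}

\begin{proof}
We first compare the connection with the parabolic structure at $p_i$. Let $z$ be a coordinate centred at $p_i$. As $U$ is affine, there is a meromorphic function $\zeta(y,x)$ of $y\in C$, depending holomorphically on $x$ near $p_i$, whose only pole in $U$ is at $y=x$, with polar part $1/(z(y)-z(x))$. Let $(X_\alpha)$ be an orthonormal basis of $\mathfrak{sl}_N$. On $V$ the Sugawara formula reads $L_{-1}=\kappa^{-1}\sum X_\alpha(-1)X_\alpha$. Using the invariance under $X_\alpha\otimes\zeta$, we obtain the usual expression of the connection on (\ref{unif}), up to a scalar term:
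$$\nabla=\frac{\partial}{\partial z}+\frac1\kappa\Big(\sum_l\zeta(p_l,x)\,\Omega_l+R(x)\Big).$$
Here $\Omega_l=\sum_{s,t} e_{st}\otimes e_{ts}$ acts on $V_{\lambda_l}\otimes V$. The term $R(x)$ comes from the action of the $X_\alpha\otimes\zeta$ on $\mathcal H$, and is holomorphic at $x=p_i$. Thus $z\nabla$ is holomorphic at $p_i$. It preserves equivariance away from $p_i$, hence everywhere. So $\nabla$ has a logarithmic pole on the bundle underlying $\cV$, with residue $-\Omega_i/\kappa$.

The module $V_{\lambda_i}\otimes V$ is the sum of the $V_{\lambda_i+\varepsilon_j}$ for which $\lambda_i+\varepsilon_j$ is dominant, and $\Omega_i$ acts on this summand by $c_j=\lambda_{i,j}-j+1$. We have
\begin{equation}\label{gap}
c_1>c_2>\dots>c_N,\qquad c_1-c_N\leq\kappa-1 .
\end{equation}
The parabolic filtration of the fibre $\cV_{p_i}\subset H^0(\cB,\cG_{p_i}\otimes\cL)$ is cut out by the subspaces $H^0(\cB,\cG_{i,N-j}\otimes\cL)$. By the Borel--Weil theorem on the flag variety at $p_i$, such a subspace corresponds to $\bigoplus_{t>j}V_{\lambda_i+\varepsilon_t}$. Hence the steps of the filtration are the sums of the eigenspaces of $\Omega_i$ with eigenvalues less than $c_j$.

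An element $\Psi$ of the commutant is a flat endomorphism of $\cV$ over $C^\circ$. It is meromorphic at $p_i$, because the singularity is regular. Its order there is an integer of the form $(c_j-c_t)/\kappa$, so it is $0$ by (\ref{gap}), unless $\Psi=0$. The flatness equation then shows that $\Psi(p_i)$ commutes with $\Omega_i$. So $\Psi$ preserves the filtration and belongs to $\End(\cV)$.

Conversely, let $\Psi\in\End(\cV)$. By (\ref{gap}) there is a frame near $p_i$ made of sections $e$ with $z\nabla e=-(c/\kappa)e$, where $c$ is one of the $c_j$. For the invariant metric, $\|e\|$ is proportional to $|z|^{-c/\kappa}$, up to a common factor, and sections with different values of $c$ are orthogonal. The entry of $\Psi$ from a section with value $c$ to one with value $c'$ vanishes at $p_i$ if $c'>c$. By (\ref{gap}) again, $\|\Psi\|^2$ is bounded. It is subharmonic on $C^\circ$, since $\Psi$ is a holomorphic section of a flat unitary bundle. Hence it is constant, and $\Psi$ is flat.
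\end{proof}

The last argument is the one familiar from \cite{MS}.

\section{Proof of Proposition \ref{P}}

In this section $(\sigma,\gamma)$ is any disjoint pair with $\chi(\sigma,\gamma)=1$ and $\cV\neq 0$, and $N\geq 1$ is the rank of $\gamma$. We establish four auxiliary results first.

\begin{lemm}\label{can}
A general $G\in\tB$ has a smallest subbundle $G_0$ with $\chi(\sigma,G_0)\geq 1$, and $\chi(\sigma,G_0)=1$. If $g\geq 1$, then $G_0=G$.
\end{lemm}

\begin{proof}
By Corollary \ref{span} there is an $S$ with $\Hom(S,G)=\CC$. So every subsheaf $G'\subset G$ has $\chi(\sigma,G')\leq 1$. If equality holds for $G'$ and $G''$, then
$$\chi(\sigma,G'\cap G'')=2-\chi(\sigma,G'+G'')\geq 1 .$$
This gives the existence of $G_0$, which is non-zero. Only finitely many classes are possible for it. Being unique, $G_0$ has constant class and varies algebraically over a dense open substack. Let $N_0$ be its rank.

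The rational map $G\mapsto\det G_0$ from $\cB$ to $\mathrm{Pic}(C)$ is constant, because $\cB$ is unirational. If $g\geq 1$, there is a line bundle $\eta$ on $C$ of order exactly $N$. Tensoring by $\eta$ preserves $\cB$, and $(G\otimes\eta)_0=G_0\otimes\eta$. Hence $\eta^{N_0}$ is trivial, and $N_0=N$.
\end{proof}

The next lemma is the main step. We stratify morphisms by their image, as Schofield does for representations of quivers in \cite{Sc}.

\begin{lemm}\label{jump}
Suppose that $G_0=G$ for general $G$. Let $Z\subset\cA\times\cB$ be an irreducible divisor along which $\Ext^1(S,G)\neq 0$. Then $Z$ does not dominate both factors.
\end{lemm}

\begin{proof}
Suppose that it does. Twisting $S$ and $G$ simultaneously by line bundles of degree $0$, we obtain a divisor with the same properties in $\cA\times\tB$, which we still call $Z$. Put $d=\dim(\cA\times\tB)=-\chi(\sigma,\sigma)-\chi(\gamma,\gamma)$.

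\emph{Step 1: the limit of the general morphism.} On $\cA\times\tB$ the kernel of $A^0\to A^1$ is a saturated subsheaf of rank one, so it is a subbundle outside a closed subset of codimension $2$. Its non-zero vectors over a dense open subset of $Z$ form an irreducible stack $Z'$ of triples $(S,G,a)$, of dimension $d$. Take a general point of $Z'$, and let $K$, $I$, $Q$ be the kernel, image and cokernel of $a$:
\begin{equation}\label{seq}
0\to K\to S\to I\to 0,\qquad 0\to I\to G\to Q\to 0 .
\end{equation}
By construction $a$ extends to a neighbourhood of $(S,G)$. So the obstruction map
$$\Ext^1(S,S)\oplus\Ext^1(G,G)\longrightarrow\Ext^1(S,G),\qquad (u,v)\longmapsto va-au,$$
is zero. Since $\Ext^2=0$, its cokernel is $\Ext^1(K,Q)$. Therefore
\begin{equation}\label{nonzero}
\Ext^1(K,Q)\neq 0 .
\end{equation}
As $Z'$ dominates $\cA$, generic smoothness shows that $K$ follows every first order deformation of $S$. So the surjection $\Ext^1(S,S)\to\Ext^1(K,I)$ is zero, that is,
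\begin{equation}\label{zero}
\Ext^1(K,I)=0 .
\end{equation}

\emph{Step 2: the stratum of $a$.} Consider the stack of pairs of sequences (\ref{seq}) with $S\in\cA$ and $G\in\tB$. It is smooth over the stack of triples $(K,I,Q)$. Let $\cT$ be its connected component containing a dense open part of $Z'$. Then
\begin{align*}
\dim\cT&=-\chi(K,K)-\chi(I,I)-\chi(Q,Q)-\chi(I,K)-\chi(Q,I)\\
&=d+1-\chi(K,Q).
\end{align*}
The stack $\cT$ dominates $\cA$ and $\tB$. If $S'$ and $G''$ come from two independent general points of $\cT$, we thus have $\Ext^1(S',G'')=0$, hence $\Ext^1(K',Q'')=0$. The map from $\cT$ to the stack of pairs $(K,Q)$ is smooth, so its image is dense in a product of two components. Consequently $\Ext^1(K',Q')=0$ at a general point of $\cT$.

By (\ref{nonzero}), $Z'$ is not dense in $\cT$. So $\dim\cT\geq d+1$ and $\chi(K,Q)\leq 0$. Together with (\ref{zero}), this shows that on a dense open substack $\cT^\circ\subset\cT$ we have
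\begin{equation}\label{gen}
\Hom(K',Q')=0,\qquad\Ext^1(K',I')=0 .
\end{equation}

\emph{Step 3: construction of a subbundle.} The map from $\cT$ to the stack of pairs $(I'\subset G')$ is smooth. So the image of $\cT^\circ$ is a dense open subset of the component containing $(I\subset G)$. It is therefore dense in the fibre of this component over the general point $G$. By (\ref{zero}), (\ref{gen}) and semicontinuity, there are a subsheaf $I'\subset G$ of the same class as $I$, and a sheaf $K'$ of the same class as $K$, such that
$$\Ext^1(K,I')=0,\qquad\Ext^1(K',I')=0,\qquad\Hom(K',G/I')=0 .$$
Start with $F=I'$. As long as there is a non-zero map $I'\to G/F$, replace $F$ by the preimage in $G$ of its image. This process stops, with $\Hom(I',G/F)=0$. Both $F$ and $F/I'$ are successive extensions of quotients of $I'$, so
$$\Ext^1(K,F)=0,\qquad\Ext^1(K',F/I')=0 .$$
The second vanishing gives $\Hom(K',G/F)=0$. Hence
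$$\chi(\sigma,G/F)=\chi(K',G/F)+\chi(I',G/F)\leq 0,$$
and $\chi(\sigma,F)\geq 1$. By (\ref{nonzero}) we have $\Ext^1(K,G)\neq 0$, so the first vanishing gives $\Ext^1(K,G/F)\neq 0$. As $K$ is locally free, $G/F$ is not a torsion sheaf. The saturation $\overline F$ of $F$ is thus a proper subbundle of $G$, and $\chi(\sigma,\overline F)\geq\chi(\sigma,F)\geq 1$. This contradicts $G_0=G$.
\end{proof}

\begin{prop}\label{simple}
Suppose that $G_0=G$ for general $G$.
\begin{enumerate}
\item For very general $S\in\cA$, one has $\Hom(S,\cV)=\CC\,a_S$.
\item One has $\End(\cV)=\CC$.
\end{enumerate}
\end{prop}

\begin{proof}
1. The locus $\Ext^1(S,G)\neq 0$ in $\cA\times\cB$ has countably many irreducible components. For very general $S$, each prime divisor $D\subset\cB$ in its fibre over $S$ comes from a divisorial component dominating $\cA$. By Lemma \ref{jump}, this component is $\cA\times D$. So these divisors $D$ do not depend on $S$. Let $m_D$ be the least order of vanishing along $\cC\times D$ of the morphisms $a_{S'}$, for $S'\in\cA$. As $S$ is very general, $a_S$ vanishes to order exactly $m_D$.

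Let $u\in\Hom(S,\cV)$, viewed as a morphism $S\to\cG\otimes\cL$. On the open substack of $\cB$ where $\Ext^1(S,G)=0$, we have $u=c\,a_S$ for a regular function $c$. By Corollary \ref{span}, for $x\in C^\circ$ every section of $\cG_x\otimes\cL$ vanishes to order at least $m_D$ along $D$. The same is then true of $u$, so $c$ has no pole along $D$. Thus $c$ is regular on $\cB$, hence constant.

2. Let $\Psi\in\End(\cV)$. By the first part, $\Psi a_S=c_S\,a_S$ for very general $S$. The number $c_S$ is a root of the characteristic polynomial of $\Psi$, whose coefficients are constant. So it takes one value $c$ on a dense subset of $\cA$. Then $(\Psi-c)\,a_S=0$ for all $S$, and $\Psi=c$ by Corollary \ref{span}.
\end{proof}

Suppose now that $G_0\neq G$, so that $g=0$. Let $\gamma_0$ and $\gamma_1$ be the classes of $G_0$ and $G_1=G/G_0$. The pairs $(\sigma,\gamma_0)$ and $(\sigma,\gamma_1)$ are disjoint, with $\chi(\sigma,\gamma_0)=1$ and $\chi(\sigma,\gamma_1)=0$. We give the indices $0$ and $1$ to the objects attached to them. In particular
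$$H:=H^0(\cB_1,\cL_1)$$
is a space of level $k$ conformal blocks for $\mathfrak{sl}_{N-N_0}$ on $(\mathbb P^1;p_1,\dots,p_n)$. Factorizations of multiplicity spaces on a Horn wall are known, see \cite{KTT} and \cite{BGM}. We need one for the bundle $\cV$ itself.

\begin{prop}\label{wall}
If $G_0\neq G$, then $\cV_0$ is non-zero and simple, and $\cV\cong\cV_0\otimes H$ on $\cC$.
\end{prop}

\begin{proof}
As $g=0$, the class of $S$ in the Grothendieck group of $\cC$ is constant on $\cA$. So $\det\RHom(S,\mathcal F)$ is independent of $S$ for every flat family $\mathcal F$. Homotheties act trivially on $\cG\otimes\cL$, on $\cG_0\otimes\cL_0$ and on $\cL_1$. We may therefore compute $\cV$, $\cV_0$ and $H$ on $\tB$, $\tB_0$ and $\tB_1$.

Let $\cP$ be the stack of extensions $0\to G_0\to G\to G_1\to 0$ with $(G_0,G_1)\in\tB_0\times\tB_1$. It is smooth and irreducible. By Lemma \ref{can}, a general $G$ has exactly one subbundle of class $\gamma_0$, so $\cP\to\tB$ is birational. Hence a general point of $\tB_0$ is the subbundle $G_0$ of a general $G$. For general $S$ it satisfies $\Hom(S,G_0)=\CC$ and $\Ext^1(S,G_0)=0$, and by minimality it has no proper subbundle $G'$ with $\chi(\sigma,G')\geq 1$. By Corollary \ref{span} and Proposition \ref{simple}, $\cV_0$ is non-zero and simple.

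On $\cP$ we have $\cL=\cL_0\otimes\cL_1$. Each $a_S$ takes its values in $\cG_0\otimes\cL$, since $\Hom(S,G_0)=\Hom(S,G)$ wherever $a_S\neq 0$. By Corollary \ref{span}, every local section of $\cV$ therefore pulls back to a section of $\cG_0\otimes\cL$. Homotheties of $G_1$ act trivially on this bundle and scale the extension classes. So its sections are constant on the fibres of $\cP\to\tB_0\times\tB_1$. We obtain an injection
$$\cV\hookrightarrow\cV_0\otimes H .$$

By Proposition \ref{SD} and Corollary \ref{span}, the right-hand side is generated over $C^\circ$ by the morphisms $a_S(G_0)\,\theta_{S'}(G_1)$, for $S,S'\in\cA$. These are defined on the closure of $\cP$ in the relative Quot scheme of $\cG$, which is proper and birational over the smooth stack $\tB$. So they descend to morphisms $S\to\cG\otimes\cL$ on $\cC\times\tB$, and the injection is onto over $C^\circ$.

Finally, a section of $\cV_0\otimes H$ near $p_i$ gives a rational section of $\cG\otimes\cL$. It is regular away from $p_i$, and also over the dense open substack of $\tB$ where $\cP\to\tB$ is an isomorphism. The remaining locus has codimension at least $2$, so the section is regular.
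\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
The representation $\rho$ is semisimple, and its commutant is $\End(\cV)$ by Proposition \ref{comm}. There are two cases.
\begin{enumerate}
\item Suppose that $G_0=G$. By Lemma \ref{can}, this always holds when $g\geq 1$. Then $\End(\cV)=\CC$ by Proposition \ref{simple}, and $\rho$ is irreducible.

\item Suppose that $G_0\neq G$. Then $g=0$, and $\End(\cV)=\End(H)$ by Proposition \ref{wall}. So $\rho$ is the sum of $m=\dim H$ copies of one irreducible representation.

It remains to see that a Horn inequality is an equality in this case. Let $J_i$ be the set of $j$ such that the fibre of $G_0$ at $p_i$ meets $G_{i,N-j+1}$ and $G_{i,N-j}$ in different subspaces. By (\ref{stair}), the equation $\chi(\sigma,G_0)=1$ reads
$$\frac1{N_0}\Big(k\deg G_0-1-\sum_i\sum_{j\in J_i}\lambda_{i,j}\Big)=\frac1N\Big(-1-\sum_i|\lambda_i|\Big).$$
Give $G$ a general flag at $x$, and use the weights $-\lambda_i/k$ at $p_i$ and $-\varpi_1/k$ at $x$. The equation says that $G_0$ has the same parabolic slope as $G$. The multiplicative Horn inequalities of \cite{AW} and \cite{B1} are the slope inequalities for the isolated subbundles of this general parabolic bundle, and $G_0$ is the only subbundle of its class. So one of them is an equality.\qedhere
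\end{enumerate}
\end{proof}

\end{document}
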